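\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exem}[thm]{Example}
\newtheorem{rema}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\inte}{int}

\title{From local to global topological stability of smooth maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a smooth map on a compact manifold is topologically stable, by homeomorphisms close to the identity, if and only if its multigerms are. The same holds for strong stability, where the homeomorphisms depend continuously on the perturbation. For a non-compact source and the Whitney $C^r$ topology, $r<\infty$, the only further condition is quasi-properness. This passage from local to global was conjectured by du Plessis and Wall, who obtained it for maps of finite singularity type with tame local trivializations. We remove both hypotheses by extending the deformation theorem of Edwards, Kirby and Siebenmann from spaces to maps.
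\end{abstract}

\tableofcontents

\section{Background and statement of the main result}

\subsection{Smooth stability}

Let $N$ and $P$ be smooth manifolds without boundary, of dimensions $n,p\ge1$, and let $f:N\to P$ be a $C^\infty$ map. We write $\Sigma$ for the set of \emph{critical points}, at which $Tf$ is not surjective. Thus $\Sigma=N$ if $n<p$. We put
\[\Delta:=f(\Sigma),\qquad \Sigma_y:=\Sigma\cap f^{-1}(y).\]
A map $g$ is \emph{equivalent} to $f$ by a pair of bijections $(h,k)$ if $g\circ h=k\circ f$. The map $f$ is \emph{smoothly stable} (resp.\ \emph{topologically stable}) if all nearby maps are equivalent to it by diffeomorphisms (resp.\ homeomorphisms).

\begin{thm}[Mather \cite{Ma1}]
A proper map is smoothly stable if and only if every set $\Sigma_y$ is finite and the germ of the map at $\Sigma_y$ is smoothly stable.
\end{thm}

The reason is that smooth stability is governed by a linear equation on vector fields, whose local solutions can be glued by partitions of unity. For non-proper maps a condition at infinity is needed (see \cite{dPV}). One says that $f$ is \emph{quasi-proper} if $f:f^{-1}(V)\to V$ is proper for some open neighborhood $V$ of $\Delta$.

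\subsection{Topological stability}

Smoothly stable maps are not dense in general. By the Thom--Mather theorem \cite{Ma2,GWPL}, topologically stable maps are dense among proper maps. However, the transversality condition used in that theorem is not necessary for stability. The monograph of du Plessis and Wall is devoted to finding an exact criterion, and proposes the following one (\cite[Conjecture 1.3]{dPW}, see also \cite[\S7.3]{Ru}).

\begin{conj}[du Plessis--Wall]
A smooth map is strongly topologically stable for the Whitney topology if and only if it is quasi-proper and locally topologically stable.
\end{conj}

A companion conjecture says that, for compact $N$, topological stability is equivalent to local topological stability.

Du Plessis and Wall prove that the conditions of the first conjecture are necessary. They prove sufficiency under two more hypotheses: the map has finite singularity type, and the unfoldings of its germs have trivializations given by \emph{tame} retractions. Tame retractions have since been constructed for particular singularities \cite{Fe}. The following example shows the difficulty that tameness is designed to avoid.

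\begin{exem}
The homeomorphisms $k_t(y)=(y^3+t)^{1/3}$ of $\R$ form an isotopy. If we try to cut it off with a bump function $\rho$, we get $y\mapsto (y^3+t\rho(y))^{1/3}$. This map is not injective as soon as $t\rho'(0)<0$. So partitions of unity cannot glue topological trivializations.
\end{exem}

\subsection{The main theorem}

We fix $r\in\{1,2,\dots,\infty\}$. Perturbations of $f$ are always $C^\infty$, and $r$ only specifies the topology.

\begin{defi}
The map $f$ is \emph{$\varepsilon$-stable} if to each $g$ in a Whitney $C^r$ neighborhood of $f$ one can associate homeomorphisms $h_g$ of $N$ and $k_g$ of $P$ such that:
\begin{itemize}
\item $g\circ h_g=k_g\circ f$, and $h_f,k_f$ are the identities;
\item $g\mapsto(h_g,k_g)$ is continuous at $f$, for the Whitney $C^0$ topology on homeomorphisms.
\end{itemize}
It is \emph{strongly stable} if $g\mapsto(h_g,k_g)$ can be chosen continuous everywhere.
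\end{defi}

\begin{defi}\label{d:local}
The map $f$ is \emph{locally $\varepsilon$-stable} if for every $y\in\Delta$ the set $\Sigma_y$ is finite and the following holds. There are open sets $U\supset\Sigma_y$ and $W\supset f(U)$ and, for $g$ in a compact-open $C^r$ neighborhood of $f$, continuous injections $h_g:U\to N$ and $k_g:W\to P$ such that:
\begin{itemize}
\item $g\circ h_g=k_g\circ f$ on $U$, and $h_f,k_f$ are the inclusions;
\item $g\mapsto(h_g,k_g)$ is continuous at $f$, for the compact-open topologies.
\end{itemize}
It is \emph{locally strongly stable} if $g\mapsto(h_g,k_g)$ can be chosen continuous everywhere.
\end{defi}

The condition at $y$ depends only on the germ of $f$ at $\Sigma_y$; see (\ref{e:cut}) below.

\begin{thm}[Main result]\label{main}
Let $f:N\to P$ be smooth. If $r=\infty$, assume that $\Sigma$ is compact. Then:
\begin{itemize}
\item[(i)] $f$ is strongly stable if and only if it is quasi-proper and locally strongly stable;
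\item[(ii)] $f$ is $\varepsilon$-stable if and only if it is quasi-proper and locally $\varepsilon$-stable.
\end{itemize}
\end{thm}

Stability of germs is also often defined by unfoldings. A smooth deformation $(f_t)_{t\in\R^q}$ of $f=f_0$ is \emph{trivial at $y$} if $f_t\circ h_t=k_t\circ f$ for small $t$. Here $h_t$ and $k_t$ are continuous families of injections, defined near $\Sigma_y$ and $y$, which are the inclusions for $t=0$. The deformation is \emph{trivial} if the same holds with homeomorphisms of $N$ and $P$.

\begin{thm}\label{deform}
Let $N$ be compact. Suppose that every $\Sigma_y$ is finite and that every smooth one-parameter deformation of $f$ is trivial at every $y\in\Delta$. Then $f$ is $\varepsilon$-stable for $r=\infty$, and in particular topologically stable. Moreover, a smooth deformation with any number of parameters is trivial as soon as it is trivial at every $y\in\Delta$.
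\end{thm}

\begin{rema}
Topological stability of germs has several definitions, so we specify which forms of the conjectures are settled.

Theorem \ref{main}(i) is the first conjecture, with local stability understood as the germ version of strong stability. When $\Sigma$ is not compact, it gives stability for the Whitney $C^\infty$ topology provided the local condition holds with one finite $r$ at all points.

For compact $N$, the two theorems give the ``if'' part of the companion conjecture under each of the three local definitions above. They give its ``only if'' part for $\varepsilon$-stability.

We do not prove that the three local definitions agree, nor that stability with no control on the homeomorphisms implies any of them.
\end{rema}

\subsection{Links with the deformation of homeomorphisms}

For topological manifolds, the substitute for partitions of unity is the following consequence of \cite[Theorem 5.1]{EK}.

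\begin{thm}[Edwards--Kirby]\label{EK}
Let $C$ be a compact subset of an open set $U\subset\R^d$. On a neighborhood of the inclusion in the space of embeddings $U\to\R^d$, there is a continuous map $e\mapsto\hat e$ to the homeomorphisms of $\R^d$, such that $\hat e=e$ on $C$ and the inclusion is sent to the identity. Both spaces have the compact-open topology.
\end{thm}

Siebenmann \cite{Si} extended this to locally cone-like spaces. Our Theorem \ref{soft} extends it to pairs $(h,k)$ preserving a map. We borrow Kirby's torus trick \cite{Ki}, the wrapping construction of Edwards, and Siebenmann's induction on strata.

The difficulty specific to maps is that the fibres of a conical map need not be compact. An automorphism with compact support in the target then has unbounded support in the source. We show that it can be chosen with sublinear displacement there, and that this is enough for the torus trick.

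\section{Proof of the main result}

The argument has a geometric part and a topological part. The first shows that a locally stable map has conical local models. The second shows that small automorphisms of such a map can be extended. We state both in the language of sheaves, which we set up first.

\subsection{Motions and soft sheaves}

Let $(T,0)$ be a pointed topological space, not necessarily Hausdorff. Let $M$ be a topological manifold. A \emph{motion} of $M$ near $A\subset M$ is a continuous map $(x,\tau)\mapsto h_\tau(x)\in M$, defined on an open neighborhood of $A\times\{0\}$ in $M\times T$, such that $h_0$ is the inclusion and each $h_\tau$ is injective.

The degree argument for invariance of domain shows that $(x,\tau)\mapsto(h_\tau(x),\tau)$ is an open embedding. Hence the germs of motions at the points $(x,0)$ form a sheaf of groups $\mathcal M_M$ on $M$. We write $1$ for the identity germ.

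A section of a sheaf over a subset always means a section of the restricted sheaf. It therefore consists of germs in the ambient space. We shall often use the following fact.
\begin{itemize}
\item[(M)] A section of $\mathcal M_M$ over a compact set $A$ is represented by a single motion, defined on a product neighborhood of $A\times\{0\}$.
\end{itemize}
Indeed, local representatives glue near $A\times\{0\}$. The resulting $h_\tau$ is injective on each member of a finite open cover of $A$. It is uniformly close to the inclusion for $\tau$ near $0$, so it is injective on a fixed neighborhood of $A$.

A sheaf of sets on a metrizable space is \emph{soft} if every section over a closed subset, possibly empty, extends to the whole space. We use the following facts \cite[II.3.3--3.4]{Go}. A section over a closed set always extends to a neighborhood. Softness is a local property, and it passes to open and to closed subspaces.

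\begin{lem}\label{strata}
Let $\mathcal F$ be a sheaf which is soft on the complement of a closed set $Z$.
\begin{itemize}
\item[(a)] Every section over a closed set containing $Z$ extends to the whole space.
\item[(b)] If $\mathcal F_{|Z}$ is soft, then $\mathcal F$ is soft.
\end{itemize}
\end{lem}

\begin{proof}
For (a), extend the section to a closed neighborhood $E$ of its domain. Then extend it from $E\setminus Z$ to the complement of $Z$, and glue. For (b), given a section over a closed set $A$, extend its restriction to $A\cap Z$ over $Z$. This gives a section over $A\cup Z$, to which (a) applies.
\end{proof}

\subsection{The geometric result}

For a continuous map $F$ between topological manifolds, let $\Sing(F)$ be the closed set of points at which $F$ is not locally homeomorphic to a projection $\R^d\times\R^p\to\R^p$. For our smooth map, $\Sing(f)\subset\Sigma$.

\begin{defi}
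A \emph{conical model} is a map between topological manifolds of the form
\[F=\id\times\varphi:\R^m\times X\to\R^m\times Y,\]
where:
\begin{itemize}
\item $Y$ is a closed cone with vertex $0$ in a Euclidean space, and $X$ is a finite, possibly empty, disjoint union of such cones;
\item $\varphi$ is continuous and $\varphi(\lambda u)=\lambda\varphi(u)$ for $\lambda\ge0$;
\item the points of $\Sing(F)$ over the origin are exactly the vertices of $\{0\}\times X$.
\end{itemize}
\end{defi}

Translations of $\R^m$ and dilations commute with $F$. So $\Sing(F)=\R^m\times S$, with $S$ closed and invariant by dilations. By compactness of $\{u\in S:|u|=1\}$, there is a constant $C_0$ such that
\begin{equation}\label{e:proper}
|u|\le C_0|\varphi(u)|\qquad\text{for all }u\in S.
\end{equation}
In particular $F$ is proper on $\Sing(F)$.

\begin{defi}\label{d:conical}
A map $f$ from a manifold to a $p$-manifold $V$ is \emph{locally conical} if its restriction to $\Sing(f)$ is proper, and if $V$ is covered by open sets $W$ with filtrations by closed subsets
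\[\emptyset=W_{-1}\subset W_0\subset\dots\subset W_p=W\]
having the following property. For $y\in W_m\setminus W_{m-1}$, the germ of $f$ at $\Sing(f)\cap f^{-1}(y)$, with target $(V,y)$, is homeomorphic to the germ of a conical model at its vertices, and $W_m$ corresponds to $\R^m\times\{0\}$.
\end{defi}

Let $E$ be a finite subset of a fibre of $f$. Consider the sequences $g_j\to f$ in the $C^\infty$ topology, with $g_j=f$ outside a fixed compact set. We say that $f$ is \emph{sequentially stable at $E$} if each such sequence has a subsequence for which $g_j\circ h_j=k_j\circ f$. Here $h_j$ and $k_j$ are continuous injections, defined on fixed neighborhoods of $E$ and $f(E)$, which converge uniformly to the inclusions.

\begin{prop}\label{geo}
\begin{itemize}
\item[(a)] If $x\in\Sigma$ and $f$ is sequentially stable at $\{x\}$, then $x\in\Sing(f)$.
\item[(b)] Suppose that $f$ is proper over an open set $V\supset\Delta$. Suppose that, for every $y\in\Delta$, the set $\Sigma_y$ is finite and $f$ is sequentially stable at $\Sigma_y$. Then $\Sigma=\Sing(f)$ and $f:f^{-1}(V)\to V$ is locally conical.
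\end{itemize}
\end{prop}

The proof is given in Section \ref{s:geo}.

\subsection{The topological result}

Let $f$ be a locally conical map with target $V$. For an open set $W\subset V$, let $\mathcal A(W)$ be the group of pairs $(h,k)$ such that:
\begin{itemize}
\item $k$ is a section over $W$ of the sheaf of motions of the target;
\item $h$ is a section over $\Sing(f)\cap f^{-1}(W)$ of the sheaf of motions of the source;
\item $f\circ h_\tau=k_\tau\circ f$ as germs.
\end{itemize}
This defines a sheaf of groups $\mathcal A$ on $V$. By properness, its stalk at $y$ consists of the pairs of germs at $\Sing(f)\cap f^{-1}(y)$ and at $y$ which satisfy this equation.

\begin{thm}\label{soft}
If $f$ is locally conical, then $\mathcal A$ is soft for every parameter space $(T,0)$.
\end{thm}

Away from the singular points we need a simpler statement. Results of this type for submersions are in \cite[\S6]{Si}.

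\begin{lem}\label{fibre}
For every $(T,0)$, the sheaf on $\R^d\times\R^p$ of motions which preserve the second coordinate is soft. In particular, taking $p=0$, the sheaf $\mathcal M_{\R^d}$ is soft.
\end{lem}

Both are proved in Section \ref{s:top}.

\subsection{Deduction of the two theorems}

Suppose that $\Sigma_y$ is finite. Take a chart of $P$ at $y$, and a bump function $\chi$ equal to $1$ near $\Sigma_y$, with support as small as we wish. For $g$ close to $f$ on this support, put
\begin{equation}\label{e:cut}
\kappa(g):=f+\chi\cdot(g-f).
\end{equation}
Then $\kappa(g)=g$ near $\Sigma_y$. Moreover $\kappa(g)$ depends continuously, for the Whitney $C^r$ topology, on the $r$-jet of $g$ along the support of $\chi$.

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Necessity.} Let $f$ be $\varepsilon$-stable. By Proposition \ref{geo}(a), $\Sigma=\Sing(f)$. So $h_g$ sends $\Sigma$ into the critical set of $g$. By multijet transversality we can choose $g$ with at most $p$ critical points in each fibre. Hence every $\Sigma_y$ is finite. The restrictions of $h_{\kappa(g)}$ and $k_{\kappa(g)}$ now show that $f$ is locally $\varepsilon$-stable, and locally strongly stable if $f$ is strongly stable.

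Suppose that $f$ is not quasi-proper. Then there are $x\in\Sigma$ and a sequence $(x_i)$ leaving every compact set, with $f(x_i)\to y:=f(x)$. By Sard's theorem, choose vectors $v_j\to0$ such that $y-v_j$ is a regular value of $f$. Put $g_j:=f+\chi v_j$.

The sequence $h_{g_j}$ tends to the identity in the Whitney topology. So for large $j$ it is the identity outside a compact set. Thus $k_{g_j}$ fixes $f(x_i)$ for large $i$, and hence fixes $y$. It follows that $h_{g_j}(x)$ is a critical point of $g_j$ near $x$, with value $y$. This contradicts the choice of $v_j$.

\medskip
\textbf{Sufficiency.} Let $f$ be proper over $V\supset\Delta$. By Proposition \ref{geo}(b), it is locally conical over $V$ and $\Sigma=\Sing(f)$.

Let $N_0\subset f^{-1}(V)$ be a neighborhood of $\Sigma$ which is closed in $N$, and compact if $r=\infty$. Choose a proper continuous function $\psi:V\to[0,\infty)$ and put, for $i\ge0$,
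\[A_i:=\psi^{-1}([i,i+1]),\qquad A_i':=N_0\cap f^{-1}(A_i).\]
The compact sets $A_i'$ form a locally finite family in $N$. Choose a locally finite family of compact neighborhoods $B_i$ of the $A'_i$, with $B_i$ empty when $A'_i$ is.

Let $T_{i,q}$ be the set $C^\infty(N,P)$, pointed at $f$, with the topology of $C^r$ convergence on $\bigcup_{|j-i|\le q}B_j$. In case (ii) we modify this topology: we keep the neighborhoods of $f$ and make every other point isolated. This lets us treat both cases at once. A motion for one topology is also a motion for any finer topology.

\emph{Step 1: the target and the critical set.}
Near $A_i$, define a sheaf $\mathcal T$ in the same way as $\mathcal A$, with parameter $g\in T_{i,q}$ and with the equation
\[g\circ h_g=k_g\circ f.\]
Its stalks are non-empty. Over $\Delta$ this is the local hypothesis applied to $\kappa(g)$, and elsewhere we can take $k=1$. Composition with a local section identifies $\mathcal A$ with $\mathcal T$ locally. By Theorem \ref{soft}, $\mathcal T$ is soft on $A_i$.

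For even $i$, choose a section over $A_i$ with parameter space $T_{i,0}$. For odd $i$, use $T_{i,1}$ and extend over $A_i$ the sections already chosen on the disjoint sets $A_i\cap A_{i\pm1}$. We have now defined $k$ along $V$ and $h$ along $\Sigma$.

\emph{Step 2: the regular points.}
Fix a Riemannian metric on $N$. For $x\notin\Sigma$, put $h'_g(x):=\exp_x\xi$, where $\xi\in(\ker T_xf)^\perp$ is the small solution of
\[g(\exp_x\xi)=k_g(f(x)).\]
On a compact subset of $N\setminus\Sigma$, the inverse function theorem gives a unique small solution when $g$ is $C^1$-close to $f$ and $k_g\circ f$ is $C^0$-close to $f$. It depends continuously on $x$ and on these data.

On such a compact set $h'_g$ is injective. Points of different fibres have different images because $k_g$ is injective. Points of the same fibre have different images because their small normal discs are disjoint.

Near $A_i'$, let $\mathcal H$ be the sheaf of germs of motions $h$ with $g\circ h_g=k_g\circ f$. Outside $\Sigma$, composition with $h'$ identifies $\mathcal H$ with the sheaf of motions preserving $f$. This sheaf is soft by Lemma \ref{fibre}.

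By Lemma \ref{strata}(a), there is a section of $\mathcal H$ over $A_i'$ equal to $h$ along $\Sigma$ and to $h'$ along the frontier of $N_0$. We choose it first for even $i$, with parameter space $T_{i,1}$. For odd $i$ we use $T_{i,2}$, and we also require agreement with the sections chosen over $A'_{i\pm1}$.

\emph{Step 3: from germs to homeomorphisms.}
Apply (M) to the unions of three consecutive sets $A_i$, and of three consecutive sets $A'_i$. For each $i$, the representatives are defined, injective and compatible on overlaps for $g$ in a neighborhood of $f$ in $T_{i,4}$.

An intersection over $i$ of neighborhoods of a map in the spaces $T_{i,4}$ is a Whitney $C^r$ neighborhood. Indeed $(B_i)$ is locally finite, and has only finitely many non-empty members if $r=\infty$. So for $g$ in a Whitney neighborhood of $f$ we obtain maps $k_g$ on $V$ and $h_g$ on $N_0$. For the same reason, they depend continuously on $g$ for the Whitney topologies: everywhere in case (i), and at $f$ in case (ii).

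A continuous self-map of a manifold which is injective on each member of a given open cover, and close enough to the identity in the Whitney topology, is a homeomorphism. Indeed it is injective, open and proper, and it preserves components. Thus $k_g$ is a homeomorphism of $V$ for $g$ near $f$. We may assume that it moves each point by less than half its distance to $P\setminus V$. It then extends by the identity to a homeomorphism of $P$.

The sets $f^{-1}(A_i)$ are compact and $k_g=\id$ outside $V$. Therefore $g\mapsto k_g\circ f$ has the same Whitney continuity as $g\mapsto k_g$. So for $g$ near $f$, the map $h'_g$ is defined on all of $N\setminus\inte N_0$, and has this continuity too. We extend $h_g$ by $h'_g$. By the criterion above, $h_g$ is a homeomorphism of $N$ for $g$ near $f$. By construction $g\circ h_g=k_g\circ f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{deform}]
Every sequence $g_j\to f$ has a subsequence lying on a smooth one-parameter deformation, at times tending to $0$. To see this, write $g_j=\exp_f\xi_j$ and take bump functions $\beta_j$ with disjoint supports and $\beta_j(1/j)=1$. After passing to a subsequence which converges fast enough,
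\[f_t:=\exp_f\Big(\sum_j\beta_j(t)\xi_j\Big)\]
is smooth. Hence $f$ is sequentially stable at every $\Sigma_y$, and Proposition \ref{geo}(b) applies with $V=P$.

Let $(f_t)$ be a deformation which is trivial at every $y\in\Delta$, and take $T=\R^q$. As in Step 1, the sheaf $\mathcal T$ is soft. So it has a global section equal to $1$ outside a fixed compact neighborhood of $\Delta$. As in Step 2, the source motion extends to $N$. By (M) and the criterion of Step 3, the deformation is trivial.

In particular, every sequence $g_j\to f$ has a subsequence which is equivalent to $f$ by homeomorphisms tending uniformly to the identity, with supports in fixed compact sets. Since $C^\infty(N,P)$ is metrizable, $f$ is $\varepsilon$-stable.
\end{proof}

\section{Conical structure of locally stable maps}\label{s:geo}

This section contains the proof of Proposition \ref{geo}.

\subsection{Critical points are topologically singular}

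Statement (a) is clear if $n<p$, so let $n\ge p$. Choose coordinates centered at $x$ and $f(x)$ in which $f=(f',f_p)$ with $df_p(0)=0$. Let $L:\R^n\to\R^{p-1}$ be a linear surjection. Take a compactly supported deformation given near $0$ by
\[f_t(w)=\big(f'(w)+tLw,\ f_p(w)+t|w|^2\big).\]
The origin is a fold point of $f_t$ when
\[\det\begin{pmatrix}d^2f_p(0)+2tI&(df'(0)+tL)^{\mathsf T}\\ df'(0)+tL&0\end{pmatrix}\neq0.\]
This determinant is a polynomial in $t$ whose coefficient of $t^{n+p-1}$ is non-zero. So $x$ is a fold point for all small $t\ne0$.

A fold has the normal form $(z,w)\mapsto(z,Q(w))$, with $Q$ a non-degenerate quadratic form. If $Q$ is definite, the map is not open. Otherwise the fibre through the origin is the cone on a product of two spheres. Its local homology at the vertex has total rank three, so it is not a manifold. In both cases $x\in\Sing(f_t)$.

Apply sequential stability to a sequence $f_{t_j}$ with $0\ne t_j\to0$. The points $h_j^{-1}(x)$ are defined for large $j$, belong to $\Sing(f)$, and tend to $x$. Since $\Sing(f)$ is closed, this proves (a).

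\subsection{Construction of the models}

Under the hypotheses of (b), statement (a) gives $\Sigma=\Sing(f)$. The restriction $f:\Sigma\to V$ is proper, so $\Delta$ is closed in $V$. Near a point of $V\setminus\Delta$ we take $W_{p-1}=\emptyset$, $X=\emptyset$ and $Y=\{0\}$.

Near $y\in\Delta$ we use two known theorems.
\begin{itemize}
\item Topologically stable maps are dense among proper smooth maps, for the Whitney $C^\infty$ topology \cite{Ma2,GWPL}.
\item A proper topologically stable map is homeomorphic to a simplicial map of locally finite complexes (\cite{Ve}, see also \cite{Sh}).
\end{itemize}
Approximate $f:f^{-1}(V)\to V$ by such maps, cut off the approximations by (\ref{e:cut}), and apply sequential stability. We obtain a simplicial map $G:|K|\to|L|$ and open embeddings $h:U\to|K|$ and $k:W\to|L|$, with
\[G\circ h=k\circ f,\qquad \Sigma_y\subset U,\qquad f(U)\subset W.\]
By properness we may shrink $W$ and $U$ so that $\Sigma\cap f^{-1}(W)\subset U$. Let $W_m$ be the preimage by $k$ of the $m$-skeleton of $L$.

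Take $y'\in W_m\setminus W_{m-1}$ and $x\in\Sigma_{y'}$. Let $\rho$ and $\sigma$ be the open simplices containing $h(x)$ and $k(y')$. Then $G(\rho)=\sigma$ and $\dim\sigma=m$. Realize their closed stars with linearly independent vertices, so that $G$ is the restriction of a linear map $\bar G$.

Near $h(x)$ and $k(y')$, the two polyhedra coincide with their tangent cones. These cones are invariant under translation by the direction spaces $E_\rho$ and $E_\sigma$ of the simplices. In particular, all points of $\rho$ near $h(x)$ lie in $\Sing(G)$. But $\Sigma_{y'}$ is finite, so $h(x)$ is isolated among the singular points of its fibre. Hence $\bar G:E_\rho\to E_\sigma$ is an isomorphism.

Choose a complement $H$ of $E_\sigma$, the same for all $x\in\Sigma_{y'}$. Then $\bar G^{-1}(H)$ is a complement of $E_\rho$. The tangent cones split as $E_\rho\times X_x$ and $E_\sigma\times Y$, with $X_x\subset\bar G^{-1}(H)$ and $Y\subset H$. After identifying $E_\rho$ and $E_\sigma$ with $\R^m$, the map $\bar G$ becomes $\id\times\varphi$ with $\varphi$ homogeneous. Put
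\[X:=\coprod_{x\in\Sigma_{y'}}X_x.\]
Near their vertices, $\R^m\times X$ and $\R^m\times Y$ are manifolds, and the singular points over the origin are exactly the vertices. By homogeneity both facts hold globally. This is the required model. \qed

\section{Extension of the automorphisms of a conical map}\label{s:top}

\subsection{Reduction to cells}

A \emph{cell} of $\R^m$ is a product of $m$ compact intervals, some of which may be points. A \emph{box} of the cell is obtained by replacing each non-degenerate interval by its interior, and each point by an open interval centered at it.

\begin{lem}\label{cells}
Let $\mathcal G$ be a sheaf of groups on $\R^m$. Suppose that, for every cell $c$ and every box of $c$, each section over $c$ which equals $1$ on $\partial c$ extends to a global section equal to $1$ outside the box. Then $\mathcal G$ is soft.
\end{lem}

\begin{proof}
Since softness is local, it suffices to extend a section $s$ given over a compact set. We first extend $s$ to a finite subcomplex of a fine cubical grid. Order the cells $c_1,\dots,c_\nu$ of this complex by increasing dimension. A thin box of $c_i$ meets none of $c_1,\dots,c_{i-1}$.

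Suppose that global sections $b_1,\dots,b_{i-1}$ have been found such that $s_i:=(b_1\cdots b_{i-1})^{-1}s$ equals $1$ on $c_1,\dots,c_{i-1}$. Then $s_i=1$ on $\partial c_i$. Let $b_i$ extend $s_{i|c_i}$ and be equal to $1$ outside a thin box. Then $s_{i+1}=1$ on $c_1,\dots,c_i$. At the end, $b_1\cdots b_\nu$ extends $s$.
\end{proof}

\subsection{Proof of Lemma \ref{fibre}}

The case $d=0$ is trivial. For $d\ge1$ we check the criterion of Lemma \ref{cells}. Let $a$ be a section over a cell $c'\times c''\subset\R^d\times\R^p$, equal to $1$ on its boundary. Let $Q$ be the closure of a box of $c'$. We may assume that $Q$ is centered at $0$.

Since $c'\cap\partial Q=\partial c'$, we can extend $a$ by $1$ over $\partial Q\times c''$. By (M), the result is represented by embeddings $e_{z,\tau}:U\to\R^d$. Here $U$ is a neighborhood of $c'\cup\partial Q$, and $(z,\tau)$ is near $c''\times\{0\}$. After shrinking, $e_{z,\tau}$ is the identity on a fixed neighborhood of $\partial Q$, and on all of $U$ when $z$ is near $\partial c''$.

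Apply Theorem \ref{EK}, with $C$ a compact neighborhood of $c'\cup\partial Q$. The homeomorphisms $\hat e_{z,\tau}$ are the identity near $\partial Q$, so they preserve $Q$. We replace them by the identity outside $Q$.

Let $s(z)\in[0,1]$ be a bump function of the coordinates normal to $c''$, equal to $1$ near $c''$ and with small support. Using Alexander's isotopy, put
\[(w,z)\mapsto\big(s(z)\,\hat e_{z,\tau}(w/s(z)),\ z\big),\]
and take the identity where $s(z)=0$. This motion is the identity for $z$ near $\partial c''$. So it extends by the identity to the required global section. \qed

\subsection{The torus trick for a conical model}

\begin{prop}\label{handle}
Let $F=\id\times\varphi:\R^m\times X\to\R^m\times Y$ be a conical model, with sheaf of automorphisms $\mathcal A$. Put $Z:=\R^m\times\{0\}$. If $\mathcal A$ is soft outside $Z$, then $\mathcal A_{|Z}$ is soft.
\end{prop}

We first describe $\varphi$ near its central fibre. Let $X_0$ be $\varphi^{-1}(0)$ minus the vertices.

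\begin{lem}\label{product}
There are an open neighborhood $O$ of $X_0$ in $X$ with $2O=O$, and a retraction $\pi:O\to X_0$ with $\pi(2u)=2\pi(u)$, such that
\[\Psi:=(\pi,\varphi):O\to X_0\times Y\]
is an open embedding.
\end{lem}

\begin{proof}
The map $F$ is non-singular along $\{0\}\times X_0$. Restrict a local product structure of $F$ over $\{0\}\times Y$. We see that near each point of $X_0$, the map $\varphi$ is isomorphic over $Y$ to the projection $\R^d\times Y\to Y$.

Let $\mathcal R$ be the sheaf on $X_0$ of germs of retractions $\pi$ onto $X_0$ for which $(\pi,\varphi)$ is a local homeomorphism. In the charts above, such a germ is exactly a germ of motion of $\R^d$ with parameter space $(Y,0)$. So $\mathcal R$ is locally soft by Lemma \ref{fibre}.

The dilation group $2^\Z$ acts on $\mathcal R$. It acts freely, properly and cocompactly on $X_0$. The quotient sheaf on $X_0/2^\Z$ is locally soft, hence soft, and so has a global section. This section is represented by an equivariant retraction $\pi$ on an invariant neighborhood $O$ of $X_0$ which avoids the vertices.

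The induced map $O/2^\Z\to(X_0\times Y)/2^\Z$ is a local homeomorphism near the compact set $X_0/2^\Z$, and is injective on that set. It is therefore an open embedding on a smaller neighborhood. By equivariance, so is $\Psi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{handle}]
We check the criterion of Lemma \ref{cells} on $Z=\R^m$. If $\theta$ is a homeomorphism between open subsets of $\R^m$, then $\theta\times\id$ commutes with $F$. So $\theta$ pulls back sections of $\mathcal A_{|Z}$ by conjugation. We denote this operation by $\theta^*$. On each stalk it depends only on the germ of $\theta$.

We may thus assume that the cell is $c=D\times\{0\}\subset\R^j\times\R^l$, where $D=[-1,1]^j$ and $j+l=m$. We write $(x,z)$ for the coordinates.

Let $a$ be a section over $c$ which equals $1$ on $\partial c$. Extend it by $1$ over $\R^j\times\{0\}$. There is a cube $D'=[-b,b]^j$ with $b<1$ such that $a=1$ for $x\notin\inte D'$. If $l=0$ we are done.

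Otherwise, let $B\subset\R^l$ be an arbitrarily small open ball centered at $0$. We shall extend $a$ to a section equal to $1$ outside $D'\times\bar B$. During the proof, $\tau$ is restricted finitely many times to a smaller neighborhood of $0$.

\medskip
\emph{Step 1: wrapping.}
We extend $a$ to a section over $Z$ which equals $1$ for $x\notin\inte D'$ and is invariant under a lattice $\Lambda\subset\R^l$.

Suppose this has been done over $\R^j\times\R^i\times\{0\}$, with a lattice of $\R^i$. Put $t:=z_{i+1}$. Pass to the quotient by this lattice. Extend the section by $1$ over $\{x\notin\inte D'\}$, and then to a neighborhood. By compactness, we obtain an invariant section $e$ over $\R^j\times\R^i\times[-\delta,\delta]\times\{0\}$ for some $\delta>0$.

Let $\theta_1(t):=t-\delta$. Let $\theta_2$ be an increasing homeomorphism of $\R$, equal to $\theta_1$ near $0$ and to the identity near $\delta$. Both send $[0,\delta]$ into $[-\delta,\delta]$. We let them act on the coordinate $t$. Over $\{0\le t\le\delta\}$, consider the section
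\[e\cdot(\theta_2^*e)^{-1}\cdot\theta_1^*e.\]
It equals $e$ near $t=0$, and the translate $\theta_1^*e$ near $t=\delta$. So it extends to a section with period $\delta$ in $t$. This section keeps the earlier periods, and equals $1$ for $x\notin\inte D'$. This completes the induction on $i$.

\medskip
\emph{Step 2: compact support in the target.}
Put $M:=\R^j\times(\R^l/\Lambda)$. We still write $F$ for $\id_M\times\varphi$. Its sheaf of automorphisms is locally isomorphic to $\mathcal A$, so it is soft on $M\times(Y\setminus\{0\})$. Consider the compact set
\[K:=D'\times(\R^l/\Lambda)\times\{v\in Y:|v|\le1\}.\]
By Lemma \ref{strata}(a), the section of Step 1 extends to a section $(h,k)$ over $M\times Y$ which equals $1$ outside $\inte K$.

By (M), $k$ is represented by injective maps $k_\tau$ of $M\times Y$ which are the identity outside $K$. In particular $k_\tau(K)\subset K$. At this stage $h$ is only a germ along $M\times S$.

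\medskip
\emph{Step 3: sublinear displacement in the source.}
Take $(\omega,u)\in F^{-1}(K)$ and write $k_\tau(\omega,\varphi(u))=(\omega',v')$. For large $|u|$, put
\begin{equation}\label{e:far}
h^\infty_\tau(\omega,u):=(\omega',u'),\qquad u':=\Psi^{-1}(\pi(u),v').
\end{equation}
To see that this is defined, rescale $u$ by the power $2^{-i}$ which brings its norm into $[1,2)$. Both $2^{-i}\varphi(u)$ and $2^{-i}v'$ have norm at most $2^{-i}$. So as $i\to\infty$, the point $2^{-i}u$ approaches the compact set $X_0\cap\{1\le|u|\le2\}$. By equivariance and uniform continuity near this set, $u'$ is defined for large $|u|$ and lies in the same cone as $u$. Moreover
\begin{equation}\label{e:small}
|u'-u|=o(|u|)\qquad\text{uniformly in $\omega$ and $\tau$.}
\end{equation}

Choose $R>C_0$ such that (\ref{e:far}) is defined and $|u'-u|<|u|/2$ for $|u|>R/2$. Outside $F^{-1}(K)$ put $h^\infty_\tau=\id$. This is continuous, because (\ref{e:far}) is the identity wherever $k_\tau$ is. On $\{|u|>R/2\}$, the map $h^\infty_\tau$ is injective and $F\circ h_\tau^\infty=k_\tau\circ F$.

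Let $\mathcal H$ be the sheaf on $M\times X$ of germs of motions covering $k$. Outside $M\times S$, the map $F$ is locally a projection. There $\mathcal H$ has the local sections $\id\times k$, so it is soft by Lemma \ref{fibre}. We have three sections of $\mathcal H$ over closed sets:
\begin{itemize}
\item $h$ over $M\times S$;
\item $1$ over the complement of $F^{-1}(\inte K)$;
\item $h^\infty$ over $\{|u|\ge R\}$.
\end{itemize}
They agree on overlaps. For the first and the third this follows from (\ref{e:proper}): a point $u\in S$ with $|u|\ge R$ has $|\varphi(u)|>1$. By Lemma \ref{strata}(a), they extend to a global section.

Outside a compact set this section is given by explicit formulas. So it is represented by maps $h_\tau$ on all of $M\times X$, for $\tau$ in a single neighborhood of $0$. These maps cover $k_\tau$, are the identity outside $F^{-1}(K)$, and equal $h^\infty_\tau$ for $|u|\ge R$.

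Let us check that $h_\tau$ is injective for $\tau$ near $0$. It preserves $F^{-1}(K)$. On this set, it is injective where $|u|\le4R$ by (M), and where $|u|\ge R$ by (\ref{e:far}). Finally, it sends $\{|u|\le R\}$ into $\{|u|<2R\}$, and $\{|u|\ge4R\}$ into $\{|u|>2R\}$.

Write $h_\tau(\omega,u)=(\omega',u')$. By (\ref{e:small}), for each $\eta>0$ there is a constant $C_\eta$ such that
\begin{equation}\label{e:sub}
|u'-u|\le C_\eta+\eta|u|\qquad\text{for all }\omega,\,u,\,\tau.
\end{equation}

\medskip
\emph{Step 4: unwrapping.}
For $\tau$ near $0$, the map $k_\tau$ is uniformly close to the identity. It has a unique lift $\tilde k_\tau$ to $\R^m\times Y$ which is close to the identity. We may assume that $\tilde k_\tau$ moves $z$ by at most $1$.

The $M$-component of $h_\tau$ is that of $k_\tau\circ F$. So $h_\tau$ has a lift $\tilde h_\tau$ to $\R^m\times X$ covering $\tilde k_\tau$. Both lifts commute with $\Lambda$ and cover injective maps of the quotients, so they are injective. Their germ along $c$ is $a$.

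\medskip
\emph{Step 5: compression.}
Let $\gamma:\R^l\to B$ be a radial homeomorphism equal to the identity near $0$. Put $\lambda(z):=\min(1,1/|z|)$. The formula
\[J(x,z,u):=\big(\lambda(z)x,\ \gamma(z),\ \lambda(z)u\big)\]
defines a homeomorphism from $\R^j\times\R^l\times X$ onto $\R^j\times B\times X$. We define $J$ in the same way with $Y$ in place of $X$. Since $\varphi$ is homogeneous, $F\circ J=J\circ F$. Put
\[\hat h_\tau:=J\tilde h_\tau J^{-1},\qquad \hat k_\tau:=J\tilde k_\tau J^{-1}\]
over $B$, and take the identity elsewhere. These maps are injective, they are the identity for $\tau=0$, and $F\circ\hat h_\tau=\hat k_\tau\circ F$.

It remains to prove continuity over $\partial B$, jointly with $\tau$. Suppose that $\tilde h_\tau$ moves $(x,z,u)$ to a different point $(x',z',u')$. Let $|z|\to\infty$ while $\lambda(z)|u|$ stays bounded. Since $|z'-z|\le1$,
\[|\gamma(z')-\gamma(z)|\to0\qquad\text{and}\qquad\lambda(z')/\lambda(z)\to1.\]
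Since $x,x'\in D'$, both $\lambda(z)x$ and $\lambda(z')x'$ tend to $0$. By (\ref{e:sub}),
\[|\lambda(z')u'-\lambda(z)u|\le C_\eta\lambda(z')+\Big(\eta\,\frac{\lambda(z')}{\lambda(z)}+\Big|\frac{\lambda(z')}{\lambda(z)}-1\Big|\Big)\lambda(z)|u|.\]
As $\eta$ is arbitrary, the left side tends to $0$. All these limits are uniform in $\tau$. Hence $\hat h$ is continuous. The proof for $\hat k$ is the same, except that the last estimate is not needed: a moved point and its image both satisfy $|v|\le1$.

Thus $(\hat h,\hat k)$ is a global section of $\mathcal A$. It extends $a$, because $J$ is the identity for $z$ near $0$. Its restriction to $Z$ equals $1$ outside $D'\times\bar B$, because $\lambda D'\subset D'$ for $\lambda\le1$. For small $B$, this set lies in the given box of $c$.
\end{proof}

\subsection{Induction on the strata: proof of Theorem \ref{soft}}

Since softness is local, we may work in an open set $W$ as in Definition \ref{d:conical}. We prove by descending induction on $m$ that $\mathcal A$ is soft on $W\setminus W_m$. For $m=p$ this set is empty.

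Assume the claim for $m$, and let $y\in W_m\setminus W_{m-1}$. Both $f$ and its conical model at $y$ are proper on their singular sets. So near $y$, the sheaf $\mathcal A$ is isomorphic to the sheaf of the model near the origin, with $W_m$ corresponding to $Z$.

By induction, the sheaf of the model is soft outside $Z$ in a neighborhood of the origin. Dilations commute with the model, so this sheaf is soft on the whole complement of $Z$. By Proposition \ref{handle}, its restriction to $Z$ is soft. By Lemma \ref{strata}(b), it is soft.

Hence $\mathcal A$ is soft near every point of $W\setminus W_{m-1}$, which proves the claim for $m-1$. The case $m=-1$ is the theorem. \qed

\end{document}
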